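\documentclass{amsart}
\usepackage{amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem*{conj}{Meridional Rank Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{exa}{Example}

\newcommand{\mr}{\operatorname{mr}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{Schubert's theorems and meridional rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cappell and Shaneson asked whether the bridge number of a knot equals the least number of meridians that generate its group. We introduce a lower bound for this meridional rank, the \emph{cluster rank}, and prove that it obeys both of Schubert's lower bounds for the bridge number: the one for connected sums, and the one for satellites with an arbitrary companion and an arbitrary pattern. We also show that it is at least the waist of the knot.

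It follows that meridional rank equals bridge number for every knot built from torus knots, knots with at most three bridges, and a large class of knots with Coxeter quotients, by any sequence of connected sums, braid satellites, Whitehead doubles, and satellites whose patterns contain no essential tangle. It also follows that a non-hyperbolic knot whose group is generated by three meridians has at most three bridges.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

We prove group-theoretic versions of two theorems of Schubert on the bridge number $b(K)$ of a knot $K\subset S^3$. Both date from 1954.

\begin{thm}[\cite{Sch}]\label{S1}
$b(K_1\#K_2)=b(K_1)+b(K_2)-1$.
\end{thm}

\begin{thm}[\cite{Sch}]\label{S2}
If $K$ is a satellite of a non-trivial knot $J$, with wrapping number $w$, then $b(K)\ge w\,b(J)$.
\end{thm}

Our motivation is the question of when homotopy can replace isotopy in the recognition of a splitting. By \cite{KN}, a closed orientable $3$-manifold has a genus $g$ Heegaard splitting if every knot can be isotoped into a fixed genus $g$ handlebody. Nakamura \cite{Nak} extended this to a general Fox reimbedding theorem. He also observed that the version for homotopy of loops fails, because Waldhausen's question on rank and genus has a negative answer \cite{BZ84,Li}.

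For bridge splittings, the corresponding question is open. The \emph{meridional rank} $\mr(K)$ is the least number of meridians that generate the group of $K$. Clearly $\mr(K)\le b(K)$.

\begin{conj}[Cappell--Shaneson {\cite[Problem 1.11]{Kir}}]
Every knot satisfies $\mr(K)=b(K)$.
\end{conj}

The conjecture holds when $\mr(K)\le2$ \cite{BZi}, for torus knots \cite{RZ}, for Montesinos knots \cite{BZ85}, and for other families with large Coxeter quotients \cite{BBK}. For satellites it has been approached one kind of pattern at a time. Cornwell and Hemminger \cite{CH} treated certain braid patterns. Boileau, Dutra, Jang and Weidmann \cite{BDJW} treated knots with graph manifold exterior, and braid satellites of companions satisfying a tameness condition. Dutra \cite{Dut} treated Whitehead doubles under a similar condition. Recently Gao, Gu, Li and Wang \cite{GGLW} treated iterated Whitehead doubles of two-bridge knots.

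One obstacle to a general theorem is that a few meridians can generate unexpected peripheral elements. For example, the clasp disk of a doubled knot writes a longitude as a product of two meridians. A pattern may then convert such an element into a new meridian of the companion at little cost. We get around this by allowing such meridians to be added for free. The resulting invariant is the \emph{cluster rank} $\nu(K)$ of Definition~\ref{cluster}. It satisfies
\[
\nu(K)\le\mr(K)\le b(K).
\]
Our main result is that it obeys the lower bounds in Theorems~\ref{S1} and~\ref{S2}, with no tameness hypothesis.

\begin{thm}\label{main}
The cluster rank has the following properties.
\begin{enumerate}
\item If a knot or non-split link $K$ is a satellite of a non-trivial knot $J$, with wrapping number $w$, then $\nu(K)\ge w\,\nu(J)$.
\item For any knots $K_1$ and $K_2$, we have $\nu(K_1\#K_2)\ge\nu(K_1)+\nu(K_2)-1$.
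\item If $F$ is a closed connected incompressible surface of positive genus in the exterior of a knot $K$, then $F$ has a compression disk in $S^3$ that meets $K$ in at most $\nu(K)$ points.
\end{enumerate}
\end{thm}

Part (3) says that $\nu(K)$ is at least Ozawa's \emph{waist} of $K$ \cite{Oza}. Parts (1) and (2) have the same invariant on both sides, so they can be iterated freely.

To state the consequence, call a pattern of wrapping number $w$ \emph{plain} if it is cut into trivial tangles by between one and four disjoint meridian disks, each meeting it in $w$ points. Closed braids and Whitehead doubles are plain. So is every knot pattern that contains no essential tangle (Lemma~\ref{notangle}). A \emph{Coxeter quotient of rank $n$} is a surjection of the knot group onto a Coxeter group of rank $n$ that takes meridians to reflections. We write $g(K)$ for the Seifert genus.

\begin{thm}\label{class}
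Let $\cC$ be the smallest class of knots that contains
\begin{itemize}
\item[(a)] every knot with $b(K)\le3$,
\item[(b)] every torus knot,
\item[(c)] every knot with $b(K)\le2g(K)$ that has a Coxeter quotient of rank $b(K)$,
\end{itemize}
and is closed under connected sums and under taking satellites of its non-trivial members with plain patterns. Then $\mr(K)=b(K)$ for every $K\in\cC$.
\end{thm}

We do not settle the conjecture in general. We also do not know whether $\nu=\mr$ for all knots, so Theorem~\ref{main}(1) gives $\mr(K)\ge w\,\mr(J)$ only for companions with $\nu(J)=\mr(J)$. These include all non-trivial members of $\cC$.

\subsection*{Outline}
Conventions and two classical tools appear in \S\ref{prelim}. In \S\ref{clusters} we define the cluster rank and show that unexpected peripheral elements come from planar surfaces with few boundary components. In \S\ref{trees} we give a criterion that bounds the cluster rank from below using an action on a tree. We apply it three times in \S\ref{families}. In \S\ref{final} we assemble the main theorem, deduce Theorem~\ref{class}, and list special cases.

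\section{Preliminaries}\label{prelim}

\subsection{Conventions and Notations}
Manifolds are piecewise-linear and orientable. Let $K$ be an oriented link in the interior of a compact connected $3$-submanifold $Y\subset S^3$, possibly $S^3$ itself. We write $E(K,Y)$ for its exterior, and $E(K)$ when $Y=S^3$. The group $\pi_1E(K,Y)$ is torsion-free. The group of a knot or non-split link in $S^3$ is not a non-trivial free product.

Each torus of $\partial N(K)$ gives a subgroup of $\pi_1E(K,Y)$, together with a positively oriented meridian in that subgroup. A \emph{peripheral pair} $(P,m)$ is a simultaneous conjugate of such a subgroup and its meridian. A \emph{meridian} is an element $m$ that occurs in a peripheral pair. Meridians are non-trivial, by homology.

\subsection{Satellites}
Let $V$ be a regular neighborhood of a non-trivial knot $J$, and let $K\subset V$. The \emph{wrapping number} $w$ is the least number of points in which $K$ meets a meridian disk of $V$. If $w\ge1$, then $K$ is a \emph{satellite} with \emph{companion} $J$ and \emph{pattern} $(V,K)$. In this case $\partial V$ is incompressible in $E(K)$. A \emph{trivial tangle} is a ball with a system of arcs that are simultaneously parallel into its boundary.

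\subsection{Cores and the Loop Theorem}
We use McCullough's relative form of Scott's core theorem.

\begin{thm}[\cite{McC}]\label{core}
Let $M$ be a connected $3$-manifold with finitely generated fundamental group, and let $A\subset\partial M$ be a compact surface. There is a compact connected submanifold $X\subset M$ with $X\cap\partial M=A$ such that $\pi_1X\to\pi_1M$ is an isomorphism.
\end{thm}

We also need the familiar fact that the loop theorem does not increase intersections with a link.

\begin{lem}\label{loop}
Let $f\colon(D^2,\partial D^2)\to(Y,F)$ be a map, where $F$ is a component of $\partial Y$. Suppose that $f|\partial D^2$ is essential in $F$, and that $f$ is transverse to $K$ with $|f^{-1}(K)|=p$. Then $F$ has a compression disk in $Y$ meeting $K$ in at most $p$ points.
\end{lem}

\begin{proof}
Arrange that the $p$ points have distinct images, and follow the tower proof of the loop theorem \cite[Chapter 4]{Hem}. At each stage, the regular neighborhood of the lifted disk meets the preimage of $K$ in $p$ short arcs. At the top, the boundary of this neighborhood is a union of spheres, containing the $2p$ endpoints of the arcs. One of the spheres contains a simple closed curve that projects to an essential loop in $F$. This curve bounds two disks on the sphere, and one of them contains at most $p$ endpoints.

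Descend the tower with this disk. Each cut-and-paste operation uses every part of the previous disk at most once, so the number of intersections with $K$ never increases.
\end{proof}

\section{Cluster Rank}\label{clusters}

In this section $E=E(K,Y)$ and $G=\pi_1E$.

\subsection{Clusters}

\begin{defn}\label{cluster}
The \emph{$k$-clusters} are the subgroups of $G$ given by the following rules.
\begin{itemize}
\item[(C1)] If $m$ is a meridian, then $\gen m$ is a $1$-cluster.
\item[(C2)] If $H$ is a $k$-cluster and $H'$ is a $k'$-cluster, then $\gen{H,H'}$ is a $(k+k')$-cluster. If $H\cap H'$ contains a meridian, then $\gen{H,H'}$ is also a $(k+k'-1)$-cluster.
\item[(C3)] If $H$ is a $k$-cluster and $(P,m)$ is a peripheral pair with $H\cap P\ne1$, then $\gen{H,m}$ is a $k$-cluster.
\end{itemize}
For $Y=S^3$, the \emph{cluster rank} $\nu(K)$ is the least $k$ for which $G$ is a $k$-cluster.
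\end{defn}

Every cluster is generated by finitely many meridians. A subgroup generated by $k$ meridians is a $k$-cluster, so $\nu(K)\le\mr(K)$. The construction of a $k$-cluster involves only $j$-clusters with $j\le k$.

A subgroup $H$ is \emph{saturated} if $m\in H$ for every peripheral pair $(P,m)$ with $H\cap P\neq1$. We write $\overline H$ for the smallest saturated subgroup containing $H$. If $H$ is a $k$-cluster, then $\overline H$ is the directed union of the $k$-clusters obtained from $H$ by applying (C3) finitely many times. Hence we may enlarge $H$ to contain any given finite subset of $\overline H$, without changing $k$ or $\overline H$. In particular, if $\overline H=G$, then $G$ is a $k$-cluster.

\subsection{Euler Characteristic}
A $k$-cluster may need more than $k$ generators, but its Euler characteristic stays under control. The cocycle argument below is of the kind used by Peterson and Thom \cite{PT}. For von Neumann dimension, see \cite[Chapter 1]{Luc}.

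\begin{lem}\label{euler}
Let $X$ be a compact connected $3$-manifold with non-empty boundary. If $\pi_1X$ is isomorphic to a $k$-cluster, then $\chi(X)\ge1-k$.
\end{lem}

\begin{proof}
For a finitely generated subgroup $H\le G$, let $Z(H)$ be the space of maps $c\colon H\to\ell^2G$ with $c(gh)=c(g)+g\,c(h)$. Evaluation on $n$ generators identifies $Z(H)$ with a closed subspace of $(\ell^2G)^n$, invariant under the right action of $G$. Let $z(H)$ be its von Neumann dimension. Every $s\ne1$ in $G$ has infinite order, so $1-s$ acts on $\ell^2G$ injectively and with dense image.

We show by induction that $z(H)\le k$ for every $k$-cluster $H$. For (C1), we have $z(\gen m)=1$.

For (C2), restriction embeds $Z(\gen{H,H'})$ in $Z(H)\oplus Z(H')$. If $m\in H\cap H'$ is a meridian, the image lies in the kernel of $(c,c')\mapsto c(m)-c'(m)$. The coboundaries show that this map has dense image in $\ell^2G$. So its kernel has dimension $z(H)+z(H')-1$.

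For (C3), choose $1\ne s\in H\cap P$. Since $s$ and $m$ commute, every $c\in Z(\gen{H,m})$ satisfies $(1-s)c(m)=(1-m)c(s)$. Hence restriction to $H$ is injective.

Finally, $X$ is homotopy equivalent to a $2$-complex with one vertex, $a$ edges and $a'$ faces. Then $Z(\pi_1X)$ is the kernel of an equivariant bounded operator $(\ell^2G)^a\to(\ell^2G)^{a'}$. Therefore $k\ge a-a'=1-\chi(X)$.
\end{proof}

\subsection{Planar Surfaces}
Let $E_H\to E$ be the cover corresponding to a subgroup $H$. A \emph{lifted meridian} is a simple closed curve in $\partial E_H$ that projects homeomorphically onto a meridian curve of $K$.

\begin{lem}\label{planar}
Let $H$ be a $k$-cluster. Let $c$ be a simple closed curve on a component of $\partial E_H$ that contains no lifted meridian, and suppose that $c$ is not null-homotopic in $E_H$. Then there is a properly embedded compact connected planar surface in $E_H$ whose boundary consists of $c$ and at most $k$ lifted meridians.
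\end{lem}

\begin{proof}
Choose finitely many meridians that generate $H$. Their conjugacy classes in $H$ are represented by disjoint lifted meridians. Let $A_1,\dots,A_n$ be annular neighborhoods of these curves, and let $A_0$ be an annular neighborhood of $c$. Theorem~\ref{core} gives a compact core $X\subset E_H$ with $X\cap\partial E_H=A_0\cup\dots\cup A_n$.

Let $X'$ be obtained from $X$ by abstractly capping off its boundary spheres. None of the $A_i$ lies on such a sphere. Attach $2$-handles to $X'$ along $A_1,\dots,A_n$. The result is simply connected, so its boundary consists of spheres $S_j$.

Let $p_j$ be the number of ends of $2$-handles in $S_j$. We have $p_j\ne0$, since $X'$ has no boundary spheres. We have $p_j\ne1$, since a meridian is not null-homotopic. By Lemma~\ref{euler},
\[
\sum_j(p_j-2)=-\chi(\partial X')=-2\chi(X')\le2k-2 .
\]
All terms of the sum are non-negative, so $p_j\le2k$ for every $j$.

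The curve $c$ divides some $S_j$ into two disks, one of which contains at most $k$ ends of $2$-handles. Remove these ends from that disk, and push the interior of what remains into $X$.
\end{proof}

We apply Lemma~\ref{planar} first to $\partial Y$ and then to $\partial N(K)$.

\begin{lem}\label{wrap}
Let $F$ be a component of $\partial Y$ that is incompressible in $E$. Suppose that every compression disk for $F$ in $Y$ meets $K$ in at least $w$ points. If $H$ is a $k$-cluster with $k<w$, then $\overline H$ meets every conjugate of $\pi_1F$ trivially.
\end{lem}

\begin{proof}
Otherwise, after enlarging $H$, some component of the preimage of $F$ in $E_H$ is not simply connected. Apply Lemma~\ref{planar} to an essential simple closed curve on that component. Project the planar surface to $E$, and cap off its meridians by meridian disks of $N(K)$. This gives a singular disk in $Y$ that has essential boundary in $F$ and meets $K$ at most $k$ times. Lemma~\ref{loop} gives $w\le k$, a contradiction.
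\end{proof}

\begin{lem}\label{periph}
Let $K$ be a non-trivial knot in $Y=S^3$, and let $H$ be a $k$-cluster. Let $(P,m)$ be a peripheral pair with $H\cap P\ne1$ and $m\notin H$. Then one of the following holds:
\begin{itemize}
\item[(i)] $H\cap P=\gen{m^n}$, where $n$ is odd and $3\le n\le k$;
\item[(ii)] $H\cap P\not\subset\gen m$, and $k\ge2g(K)$.
\end{itemize}
\end{lem}

\begin{proof}
Let $B$ be the component of $\partial E_H$ with fundamental group $H\cap P$. It contains no lifted meridian.

Suppose that $H\cap P\not\subset\gen m$. Choose a simple closed curve on $B$ whose class is not a power of $m$. Lemma~\ref{planar} gives a planar surface $R$ with $-\chi(R)\le k-1$. Its projection represents a non-zero class in $H_2(E,\partial E)\cong\Z$, because its boundary has non-zero longitudinal coefficient. The singular Thurston norm equals the Thurston norm \cite[Corollary 6.18]{Gab}. Hence $2g(K)-1\le k-1$.

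Suppose instead that $H\cap P=\gen{m^n}$ with $n\ge2$. Apply Lemma~\ref{planar} to the core of the annulus $B$, obtaining a planar surface $R$. Homology in $E$ gives $n\le k$. The projection $R\to E$ is a proper immersion. We may isotope $R$ so that its boundary curves project onto disjoint meridian curves, one of which is covered $n$ times. Perturb the projection to a generic immersion whose boundary has exactly $n-1$ double points. These points are the endpoints of the double arcs, so $n-1$ is even.
\end{proof}

\section{Actions on Trees}\label{trees}

\subsection{Separated Collections}
Let a group $G$ act on a tree $\cT$ without inversions. A \emph{block} is a pair $(H,\Lambda)$, where $H\le G$ and $\Lambda$ is a non-empty $H$-invariant subtree, such that $H$ acts freely on the set of edges outside $\Lambda$. The subtree may be a single vertex.

An element of $H$ that fixes a point outside $\Lambda$ also fixes the path from that point to $\Lambda$. So it is enough to check freeness on the edges leaving $\Lambda$. For the same reason, every vertex fixed by a non-trivial element of $H$ lies in $\Lambda$. The \emph{conjugate} of a block by $g\in G$ is $(gHg^{-1},g\Lambda)$.

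A finite collection of blocks $(H_i,\Lambda_i)$ is \emph{separated} if the group $H$ generated by the $H_i$ is their free product, and every subgroup of $H$ that fixes a vertex is conjugate in $H$ into some $H_i$. The next lemma is a simple form of Weidmann's Nielsen method \cite{Wei}.

\begin{lem}\label{nielsen}
Given finitely many blocks, we can replace each by a conjugate, without changing the group they generate, so that either two of the subtrees meet or the collection is separated.
\end{lem}

\begin{proof}
Suppose that the $\Lambda_i$ are disjoint. Let $S$ be the smallest subtree containing all of them. Call an edge of $S$ \emph{connecting} if it lies in no $\Lambda_i$. There are finitely many connecting edges.

Suppose that two distinct connecting edges $e$ and $e'$ leave the same $\Lambda_i$, and that $he'=e$ for some $h\in H_i$. Conjugate by $h$ every block whose subtree lies beyond $e'$, as seen from $\Lambda_i$. This does not change $H$. Either two subtrees now meet, or the number of connecting edges has decreased. So we may assume that no such pair of edges exists.

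Let $U_i$ be the set of vertices outside $S$ whose nearest vertex in $S$ lies in $\Lambda_i$. A non-trivial $h\in H_i$ takes each connecting edge leaving $\Lambda_i$ to an edge that leaves $\Lambda_i$ and is not in $S$. Hence $h$ maps the vertices of $S-\Lambda_i$ into $U_i$, and it maps $U_j$ into $U_i$ for every $j\ne i$.

It follows that an alternating product of two or more non-trivial elements of the $H_i$ moves every vertex of $S$ out of $S$. So $H$ is the free product of the $H_i$. Moreover, the stabilizer in $H$ of a vertex $u\in S$ lies in $H_i$ if $u\in\Lambda_i$, and is trivial if $u$ lies in no $\Lambda_i$.

The union $HS$ is a subtree, since $hS$ meets $S$ whenever $h\in H_i$. A subgroup of $H$ that fixes a vertex of $\cT$ also fixes the nearest vertex of $HS$. It is therefore conjugate in $H$ into some $H_i$.
\end{proof}

\subsection{Admissible Families}
Now let $G$ be the group of a knot or non-split link $K\subset S^3$. Suppose that every peripheral subgroup fixes a vertex of $\cT$.

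\begin{defn}
An \emph{admissible family} is a conjugation-invariant family of blocks with positive integer weights, such that the following hold.
\begin{itemize}
\item[(F1)] The group of each member is saturated.
\item[(F2)] Each meridian lies in the group of a member of weight $1$.
\item[(F3)] If two members of weights $a$ and $a'$ have intersecting subtrees, then their groups lie in the group of a single member of weight at most $a+a'$. If their groups share a meridian, this weight can be taken to be at most $a+a'-1$.
\end{itemize}
\end{defn}

\begin{prop}\label{criterion}
Every admissible family has a member of weight at most $\nu(K)$ whose group is $G$.
\end{prop}

\begin{proof}
Given a finite collection of members, apply Lemma~\ref{nielsen} and (F3) alternately. Each use of (F3) reduces the number of members. We therefore end with a separated collection that generates a group containing the original one, and whose total weight is no larger.

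The group $H$ generated by a separated collection of members is saturated. Indeed, for a peripheral pair $(P,m)$, the group $H\cap P$ fixes a vertex. So it is conjugate in $H$ into the group of one member, and (F1) applies.

We claim that every $k$-cluster lies in the group generated by a separated collection of total weight at most $k$. We use induction on the construction of the cluster. Rule (C1) is covered by (F2). Rule (C3) and the first part of (C2) are covered by the two preceding paragraphs.

For the second part of (C2), suppose that a meridian $m$ lies in the groups generated by two separated collections. It fixes a vertex $v$. Conjugating each collection by an element of the group it generates, we may assume that $m$ lies in the group of one member of each. The subtrees of these two members both contain $v$. By (F3) we can merge them while lowering the total weight by at least $1$. Separating the resulting collection proves the claim.

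Apply the claim to the $\nu(K)$-cluster $G$. Since $G$ is not a non-trivial free product, one member of the collection has group $G$.
\end{proof}

\section{Incompressible Surfaces, Satellites and Sums}\label{families}

\subsection{Closed Incompressible Surfaces}\label{light}
Let $K$ be a knot or non-split link. Let $F\subset E(K)$ be a closed connected incompressible surface of positive genus, splitting $S^3$ as $Y\cup_FZ$ with $K\subset Y$. The surface $F$ compresses in $S^3$ but not in $Z$, so it compresses in $Y$. Let $w\ge1$ be the least number of points in which a compression disk for $F$ in $Y$ meets $K$.

Let $\cT$ be the Bass--Serre tree of the splitting
\[
G=\pi_1E(K,Y)*_{\pi_1F}\pi_1Z .
\]
Its vertices are the \emph{$Y$-vertices} and the \emph{$Z$-vertices}, and we write $G_v$ for the stabilizer of $v$. For a $Y$-vertex $y$, the group $G_y$ is identified with $\pi_1E(K,Y)$ up to an inner automorphism. So clusters and saturation make sense within $G_y$. Every peripheral pair of $G$ is a peripheral pair of some $G_y$.

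A \emph{light block} of weight $k$ is a pair $(\overline B,\{y\})$, where $B$ is a $k$-cluster of $G_y$ with $k<w$, and the saturation is taken in $G_y$. It is a block by Lemma~\ref{wrap}. A non-trivial element of $\overline B$ fixes no vertex other than $y$. Hence a peripheral pair of $G$ that meets $\overline B$ non-trivially is a peripheral pair of $G_y$. So $\overline B$ is saturated in $G$.

\begin{prop}\label{waist}
In this situation, $\nu(K)\ge w$.
\end{prop}

\begin{proof}
Take the light blocks, together with the block $(G,\cT)$ of weight $w$. Conditions (F1) and (F2) are clear. For (F3), two light blocks at the same vertex are merged by (C2). If the resulting weight is at least $w$, or if one of the two blocks is not light, we use $(G,\cT)$ instead. The group of a light block acts freely on edges, so it is not $G$. Now apply Proposition~\ref{criterion}.
\end{proof}

\subsection{Satellites}
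Now let $Y=V$ be a solid torus and $Z=E(J)$. Write $G_J=\pi_1E(J)$; it is the stabilizer of a $Z$-vertex $z_0$. Let $\mu$ and $\lambda$ be the meridian and longitude of $J$. For a $Y$-vertex $y$, let $N_y\le G_y$ be the kernel of the map to $\pi_1V\cong\Z$. It contains all the meridians of $K$ in $G_y$. It also contains the conjugate of $\mu$ in the stabilizer of each edge at $y$.

We replace $(G,\cT)$ by a family of smaller blocks. Let $C\le G_J$ be saturated with respect to $J$, and let $Z_C\to Z$ be the corresponding cover. By saturation, each component of $\partial Z_C$ is either a plane or the cover of $\partial V$ with group $\gen{\mu,\lambda^d}$ for some $d\ge0$. A component of the second kind is the boundary of a cyclic cover of $V$, which is infinite cyclic if $d=0$. Glue to each such component the part of that cyclic cover lying over $E(K,V)$.

Call the resulting manifold $M_C$. It maps to $E(K)$ by a map that is a covering on each piece, and its only unglued boundary components over $\partial V$ are planes. By Bass--Serre theory, $\pi_1M_C$ injects into $G$, and the universal cover of $M_C$ embeds in that of $E(K)$ as the union of the pieces indexed by a subtree $\Lambda_C\ni z_0$. Write $\widehat C\le G$ for the image of $\pi_1M_C$.

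\begin{lem}\label{hat}
The pair $(\widehat C,\Lambda_C)$ is a block with the following properties.
\begin{enumerate}
\item $\widehat C$ is transitive on the $Z$-vertices of $\Lambda_C$, and $\widehat C\cap G_J=C$.
\item If $y\in\Lambda_C$ is a $Y$-vertex, then $N_y\le\widehat C$, and all edges at $y$ lie in $\Lambda_C$.
\item $\widehat C$ is saturated in $G$.
\item If $C\le C'$, then $\widehat C\le\widehat{C'}$. The construction commutes with conjugation by $G_J$.
\end{enumerate}
\end{lem}

\begin{proof}
An edge leaving $\Lambda_C$ corresponds to a plane in $\partial Z_C$, so its stabilizer in $\widehat C$ is trivial. Thus the pair is a block.

Part (1) holds because $Z_C$ is the only piece of $M_C$ over $Z$. Part (2) holds because each cyclic cover of $V$ has connected boundary, and we glued along that boundary. For (3), suppose that a peripheral subgroup $P\le G_y$ meets $\widehat C$ non-trivially. Then $y\in\Lambda_C$, so the meridian of $P$ lies in $N_y\le\widehat C$. For (4), the covering $Z_C\to Z_{C'}$ extends over the cyclic covers of $V$ to a map $M_C\to M_{C'}$. Conjugation by $G_J$ only changes the base point in $Z_C$.
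\end{proof}

A \emph{heavy block} of weight $wk$ is a conjugate of $(\widehat C,\Lambda_C)$, where $C$ is the saturation of a $k$-cluster of $G_J$. Taking the cluster to be $\gen\mu$, we see that each $N_y$ lies in the group of a heavy block of weight $w$.

\begin{prop}\label{satellite}
If a knot or non-split link $K$ is a satellite of $J$ with wrapping number $w$, then $\nu(K)\ge w\,\nu(J)$.
\end{prop}

\begin{proof}
We show that the light and heavy blocks form an admissible family. Condition (F1) has been checked. For (F2), use a light block if $w\ge2$, and a heavy block containing $N_y$ if $w=1$. For (F3) there are three cases.

\emph{Case 1: both blocks are light.} They lie at the same vertex $y$. By (C2), their groups lie in the saturation of a $k$-cluster of $G_y$. Here $k$ is the sum of the weights, or one less if the groups share a meridian. If $k<w$, this gives a light block. If $k\ge w$, use a heavy block of weight $w$ containing $N_y$.

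\emph{Case 2: one block is light and the other is heavy.} The vertex $y$ of the light block lies in the subtree of the heavy block. The light group is generated by meridians of $G_y$, so it lies in $N_y$. By Lemma~\ref{hat}(2) it lies in the heavy group. So we can discard the light block, which lowers the total weight by at least $1$.

\emph{Case 3: both blocks are heavy}, of weights $wk$ and $wk'$. By Lemma~\ref{hat}(2), their subtrees share a $Z$-vertex. After conjugating both blocks, we may assume that it is $z_0$. By Lemma~\ref{hat}(1) and (4), the groups are $\widehat C$ and $\widehat{C'}$, where $C$ and $C'$ are saturations of a $k$-cluster and a $k'$-cluster of $G_J$. Both groups lie in the heavy block of $\overline{\gen{C,C'}}$, which has weight $w(k+k')$.

Suppose that the groups also share a meridian of $K$. It fixes a $Y$-vertex $y$, and $y$ lies in both subtrees. Choose the common $Z$-vertex to be adjacent to $y$. The edge between these two vertices is fixed by a meridian of $J$ that lies in $N_y$. This meridian belongs to $\widehat C\cap\widehat{C'}\cap G_J=C\cap C'$. By (C2), we may take the weight to be $w(k+k'-1)\le wk+wk'-1$.

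Proposition~\ref{criterion} now gives a member of weight at most $\nu(K)$ with group $G$. It is not light, so it is heavy, of weight $wk$ say. By Lemma~\ref{hat}(1), the group $G_J$ is the saturation of a $k$-cluster. Hence $k\ge\nu(J)$.
\end{proof}

\subsection{Connected Sums}

\begin{prop}\label{sum}
If $K=K_1\#K_2$, then $\nu(K)\ge\nu(K_1)+\nu(K_2)-1$.
\end{prop}

\begin{proof}
The unknot has cluster rank $1$, so we may assume that both summands are non-trivial. Write $E(K)=E(K_1)\cup Q\cup E(K_2)$, where $Q$ is the product of a pair of pants with the meridian circle. Let $\cT$ be the associated Bass--Serre tree. It has $Q$-vertices, and vertices of types $1$ and $2$.

Each $Q$-vertex $q$ determines a meridian $\mu_q$, which generates the center of $G_q$. Every peripheral pair of $G$ has the form $(P,\mu_q)$ with $P\le G_q$. Put $G_i=\pi_1E(K_i)$. We have $G=G_1*_{\Z}G_2$, amalgamated along a meridian. Abelianizing the other factor gives retractions $r_i\colon G\to G_i$, which take meridians to meridians.

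Let $C_i$ be the saturation of a $k_i$-cluster of $G_i$, and put
\[
D=r_1^{-1}(C_1)\cap r_2^{-1}(C_2).
\]
Call a $Q$-vertex $q$ \emph{active} if $\mu_q\in D$. Let $\Lambda$ be a component of the union of the closed stars of the active vertices, and let $H$ be the stabilizer of $\Lambda$ in $D$. Give $(H,\Lambda)$ the weight $k_1+k_2-1$. We claim that these pairs form an admissible family.

First we check that $(H,\Lambda)$ is a block. An edge $e$ leaving $\Lambda$ joins a vertex $v\in\Lambda$, say of type $1$, to an inactive $Q$-vertex $q'$. The vertex $v$ also has an active neighbor $q$. The meridians $\mu_q$ and $\mu_{q'}$ are conjugate in $G_v$, and $r_2(G_v)$ is abelian. So $r_2(\mu_{q'})=r_2(\mu_q)\in C_2$.

The map $r_1$ takes $G_v$ isomorphically onto $G_1$, and it takes $(G_e,\mu_{q'})$ to a peripheral pair. If $H\cap G_e\ne1$, then $r_1(\mu_{q'})\in C_1$ by saturation. This would make $q'$ active. Hence $H\cap G_e=1$, and $(H,\Lambda)$ is a block.

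For (F1), suppose that $H\cap G_q\ne1$. Then $q\in\Lambda$, so $\mu_q\in D$. Since $\mu_q$ fixes $q$, it lies in $H$. For (F2), use the $1$-clusters $\gen{r_i(\mu_q)}$ and the component containing $q$.

For (F3), let $(H',\Lambda')$ be a second member, defined by $C_i'$ and $k_i'$, and suppose that $\Lambda$ meets $\Lambda'$. Put $C_i''=\overline{\gen{C_i,C_i'}}$, and take the member defined by these groups whose subtree contains $\Lambda\cup\Lambda'$. Its group contains $H$ and $H'$.

The subtrees $\Lambda$ and $\Lambda'$ share a vertex $v$ that is not a $Q$-vertex; say $v$ has type $1$. As above, $r_2(\mu_q)$ is the same for all neighbors $q$ of $v$. This meridian therefore lies in $C_2\cap C_2'$. By (C2), the new member can be given the weight
\[
(k_1+k_1')+(k_2+k_2'-1)-1,
\]
which is the sum of the two weights. If $H$ and $H'$ share a meridian, then its image under $r_1$ lies in $C_1\cap C_1'$, and the weight drops by $1$ more.

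Proposition~\ref{criterion} gives a member with $H=G$ and $k_1+k_2-1\le\nu(K)$. For this member $C_i=G_i$, so $k_i\ge\nu(K_i)$.
\end{proof}

\section{Main Theorem and Examples}\label{final}

\subsection{Main Theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
Parts (1), (2) and (3) are Propositions~\ref{satellite}, \ref{sum} and~\ref{waist}.
\end{proof}

Call a knot \emph{tight} if $\nu(K)=b(K)$. Tight knots satisfy the Meridional Rank Conjecture. We prove Theorem~\ref{class} by showing that every member of $\cC$ is tight.

\subsection{Tight Knots}

\begin{lem}\label{rep}
Let $K$ be a non-trivial knot, and let $\rho$ be a representation of its group on a finite-dimensional vector space $W$. Suppose that, for each meridian $m$, the space $L_m=\im(\rho(m)-1)$ is a line and $\rho(m)^n\ne1$ for all odd $n$. If the lines $L_m$ span $W$, then $\nu(K)\ge\min\{\dim W,2g(K)\}$.
\end{lem}

\begin{proof}
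For a subgroup $H$, let $W_H$ be the sum of the spaces $\im(\rho(h)-1)$ over $h\in H$. The identity $gh-1=(g-1)h+(h-1)$ shows that $W_{\gen{H,H'}}=W_H+W_{H'}$.

We claim that $\dim W_H\le k$ for every $k$-cluster $H$ with $k<2g(K)$. This is clear for (C1). It holds for (C2) because a shared meridian $m$ gives $L_m\subset W_H\cap W_{H'}$. In (C3), Lemma~\ref{periph} shows that $m^n\in H$ for some odd $n$. The space $\im(\rho(m)^n-1)$ is a non-zero subspace of $L_m$. So $L_m\subset W_H$, and adding $m$ does not change $W_H$. Since $W_G=W$, the lemma follows.
\end{proof}

\begin{prop}\label{base}
The knots in (a), (b) and (c) of Theorem~\ref{class} are tight. Moreover, every knot satisfies $\nu(K)\ge\min\{b(K),3\}$.
\end{prop}

\begin{proof}
For (c), apply Lemma~\ref{rep} to the geometric representation of the Coxeter group.

For (b), let $K$ be the $(p,q)$ torus knot with $2\le p<q$. Then $b(K)\le p\le(p-1)(q-1)=2g(K)$. It is enough to find a $p$-dimensional representation as in Lemma~\ref{rep}; compare \cite{Cor}. The knot group is $\gen{x,y\mid x^p=y^q}$, with meridian $m=x^ry^{-s}$, where $qr-ps=1$.

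Let $A$ be the $p\times p$ companion matrix whose eigenvalues are $2^{qr}$ times the $p$-th roots of unity. Let $B$ be the companion matrix whose eigenvalues are $2^{ps}$ times $p$ distinct $q$-th roots of unity. Choose $r'$ and $s'$ with $rr'\equiv1\pmod p$ and $ss'\equiv1\pmod q$, and put
\[
\rho(x)=2^q(2^{-qr}A)^{r'},\qquad\rho(y)=2^p(2^{-ps}B)^{s'}.
\]
Then $\rho(x)^p=\rho(y)^q=2^{pq}$ and $\rho(m)=AB^{-1}$. The matrix $A-B$ has rank one, and $|\det\rho(m)|=2^p$, so $\rho(m)$ has infinite order. Since $A$ and $B$ have no common eigenvalue, $\rho$ is irreducible \cite[Proposition 3.3]{BH}. The span of the lines $L_m$ is invariant, so it is the whole space.

Part (a) follows from the last assertion, which we now prove. Let $K$ be non-trivial. By Lemma~\ref{periph}, rule (C3) never enlarges a $1$-cluster. The only meridian in $\gen m$ is $m$, by homology. So every $1$-cluster is cyclic, and $\nu(K)\ge2$.

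Suppose that $\nu(K)=2$. By Theorem~\ref{main}(2), the knot $K$ is prime. An essential torus in the exterior of a prime knot has wrapping number at least $2$, so Theorem~\ref{main}(1) shows that there is no such torus. If $K$ is a torus knot, then $b(K)=2$ by (b). So we may assume that $K$ is hyperbolic.

If (C3) never enlarges a $2$-cluster, then every $2$-cluster is generated by at most two meridians. In that case $b(K)=2$ by \cite{BZi}.

Otherwise, case (ii) of Lemma~\ref{periph} occurs for some $2$-cluster $H$ and some pair $(P,m)$ with $m\notin H$. Lemma~\ref{planar} gives a planar surface in $E_H$ bounded by a curve representing an element $s\in P-\gen m$, and at most two lifted meridians. The norm estimate in the proof of Lemma~\ref{periph} shows that there are exactly two. The image of the group of this pair of pants is non-abelian. For if not, a meridian in $H$ would commute with $s$, and it would then equal $m$.

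Two non-commuting parabolics with parabolic product generate a thrice-punctured sphere group. So we have an essential immersed thrice-punctured sphere in $S^3-K$. It cannot be made embedded, because two of its boundary curves have non-zero intersection number. By Agol's theorem \cite{Ago}, an orientable hyperbolic manifold containing such a surface is the Whitehead link complement or a Dehn filling of one of its cusps. Since $H_1E(K)=\Z$, the filling slope is $1/n$, and $E(K)$ is a twist knot exterior. By \cite{GL}, the knot $K$ is a twist knot, so $b(K)=2$.
\end{proof}

\begin{prop}\label{closure}
A connected sum of tight knots is tight. If $K$ is a satellite of a non-trivial tight knot $J$, with a plain pattern of wrapping number $w$, then $\nu(K)=\mr(K)=b(K)=w\,b(J)$.
\end{prop}

\begin{proof}
The first assertion follows from Theorem~\ref{main}(2) and the elementary bound $b(K_1\#K_2)\le b(K_1)+b(K_2)-1$.

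For the second, Theorem~\ref{main}(1) gives $\nu(K)\ge w\,b(J)$, so it remains to bound $b(K)$ from above. A minimal bridge sphere for $J$ meets $V$ in $2b(J)\ge4$ meridian disks. Add parallel copies to the disks in the definition of a plain pattern until there are $2b(J)$ of them. By an isotopy of $K$ in $V$, we may assume that the two systems of disks agree.

Each side of the sphere then contains $b(J)$ pieces of $V$. They are regular neighborhoods of the bridges of $J$, and each meets $K$ in a trivial tangle of $w$ arcs. So each side meets $K$ in a trivial tangle of $w\,b(J)$ arcs, and $b(K)\le w\,b(J)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{class}]
By Propositions~\ref{base} and~\ref{closure}, every member of $\cC$ is tight.
\end{proof}

\subsection{Special Cases}

\begin{exa}
A closed braid is cut by one meridian disk into a product tangle, so it is plain. Every knot with graph manifold exterior is built from torus knots by cabling and connected sums, so it lies in $\cC$. This recovers the theorem on such knots in \cite{BDJW}.
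\end{exa}

\begin{exa}
A Whitehead pattern, with any twisting, has wrapping number $2$ and is cut by one disk into a rational tangle. Hence every $n$-fold iterated Whitehead double of a non-trivial tight knot $J$ satisfies $\mr=b=2^nb(J)$. The case of two-bridge $J$ was treated in \cite{GGLW}. Here $J$ may also be any three-bridge knot, any torus knot, or any connected sum of such knots. The doublings may be mixed with cablings and further sums in any order.
\end{exa}

Plain patterns are much more general than these examples suggest. Say that a pattern $(V,K)$ \emph{contains an essential tangle} if there is a ball $B\subset V$ meeting $K$ in a non-empty union of arcs, other than a single unknotted arc, such that $\partial B-K$ is incompressible in $V-K$.

\begin{lem}\label{notangle}
A knot pattern that contains no essential tangle is plain.
\end{lem}

\begin{proof}
Let $D$ be a meridian disk meeting $K$ in $w$ points. By minimality, $D-K$ is incompressible in $V-K$. Cut $V$ along $D$ to get a ball. Cut this ball along a maximal system of disjoint disks that miss $K$ and leave at least one arc of $K$ in each piece.

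Let $B$ be one of the pieces, shrunk slightly. By maximality, $\partial B-K$ has no compression disk in that piece that misses $K$. An innermost circle argument moves any compression disk in $V-K$ off $D$ and off the cutting disks, and hence into the piece. So $\partial B-K$ is incompressible in $V-K$. By hypothesis, $B\cap K$ is a single unknotted arc. This holds for every piece, so $D$ cuts $(V,K)$ into a trivial tangle.
\end{proof}

For arbitrary companions and patterns we obtain the following.

\begin{coro}
Let $K$ be a satellite knot with companion $J$ and wrapping number $w$.
\begin{enumerate}
\item We have $\mr(K)\ge2w$, and $\mr(K)\ge3w$ unless $J$ is a two-bridge knot.
\item If $J$ is tight, then $b(K)-\mr(K)$ is bounded by a constant that depends only on the pattern.
\end{enumerate}
\end{coro}

\begin{proof}
Part (1) follows from Theorem~\ref{main}(1) and Proposition~\ref{base}.

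For (2), cut the pattern along a disk meeting it in $w$ points. This gives a tangle in $D^2\times I$; let $c$ be its number of local maxima in some Morse position. Placing the tangle along a monotone arc of $J$ gives $b(K)\le w\,b(J)+c$. On the other hand, $\mr(K)\ge w\,b(J)$.
\end{proof}

\begin{coro}
A non-hyperbolic knot satisfies $\mr(K)\ge\min\{b(K),4\}$. In particular, the Meridional Rank Conjecture holds for every non-hyperbolic knot with $\mr(K)\le3$ or $b(K)\le4$.
\end{coro}

\begin{proof}
Torus knots are tight, and a prime satellite has $\nu\ge4$ by Theorem~\ref{main}(1). Suppose that $K=K_1\#K_2$ has non-trivial summands and $\nu(K)\le3$. Then $\nu(K_1)=\nu(K_2)=2$ by Theorem~\ref{main}(2). By Proposition~\ref{base}, both summands are two-bridge knots, so $K$ is tight.
\end{proof}

\subsection{From Homotopy to Isotopy}
We close by restating Theorem~\ref{class} as a reimbedding theorem. Its hypothesis is only $\pi_1$-surjectivity, which is not enough in the setting of closed manifolds \cite[\S6.3]{Nak}.

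\begin{coro}
Let $K\in\cC$. Let $B\subset S^3$ be a ball meeting $K$ in a trivial tangle, and suppose that $\pi_1(B-K)\to\pi_1(S^3-K)$ is surjective. Then the pair $(B,B\cap K)$ can be reimbedded in $(S^3,K)$ so that the complementary tangle is also trivial.
\end{coro}

\begin{proof}
If $B\cap K$ has $n$ arcs, then $\pi_1(B-K)$ is generated by $n$ meridians. So $b(K)=\mr(K)\le n$. Perturb a minimal bridge sphere to an $n$-bridge sphere, and map $(B,B\cap K)$ onto one of its sides.
\end{proof}

\end{document}
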